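\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

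\numberwithin{equation}{section}

\title[Riesz transforms and Jones' square function]{Riesz transforms, Jones' square function and rectifiability in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<n<d$ be integers. We prove that every finite measure $\mu$ on $\R^d$ with $\mu(B(x,r))\leq r^n$ for all $x$ and $r$ satisfies
$$
\int\!\!\int_0^\infty \beta_\mu(x,r)^2\,\frac{\mu(B(x,r))}{r^n}\,\frac{dr}r\,d\mu(x)
\leq C\Bigl(\sup_{\ve>0}\|\RR_\ve\mu\|_{L^2(\mu)}^2+\mu(\R^d)\Bigr),
$$
where $\RR_\ve$ is the truncated $n$-dimensional Riesz transform. This gives a geometric description of the non-atomic measures with $L^2$ bounded Riesz transform in every codimension. It also shows that a set of finite $\HH^n$ measure with bounded Riesz transform is $n$-rectifiable, with no assumption on its lower density.
\end{abstract}

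\maketitle

\section{Introduction}

Fix integers $0<n<d$. A set $E\subset\R^d$ is $n$-rectifiable if countably many Lipschitz images of $\R^n$ cover $\HH^n$-almost all of it. A measure is $n$-rectifiable if it is absolutely continuous with respect to $\HH^n|_E$ for such a set. For a Radon measure $\mu$ put
$$
\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad
\beta_\mu(x,r)^2=\inf_L\frac1{r^{n+2}}\int_{B(x,r)}\dist(y,L)^2\,d\mu(y),
$$
where $L$ runs over the affine $n$-planes. We say that $\mu$ has $n$-growth if $\theta_\mu$ is bounded. It is $n$-AD-regular if moreover $\theta_\mu(x,r)$ is bounded below for $x\in\supp\mu$ and $r\leq\diam(\supp\mu)$. The Jones--Wolff energy of $\mu$ is
$$
\WW(\mu)=\int\!\!\int_0^\infty\beta_\mu(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x).
$$
The $n$-dimensional Riesz kernel is $K(x)=x/|x|^{n+1}$, and
$$
\RR_\ve\mu(x)=\int_{|x-y|>\ve}K(x-y)\,d\mu(y).
$$
The Riesz transform is bounded in $L^2(\mu)$ if the operators $f\mapsto\RR_\ve(f\mu)$ are bounded there uniformly in $\ve$. The same terminology is used for other kernels.

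David and Semmes \cite{DS} proved that an $n$-AD-regular measure is uniformly rectifiable exactly when $\beta_\mu(x,r)^2\,d\mu(x)\frac{dr}r$ is a Carleson measure, and exactly when all smooth odd $n$-dimensional singular integrals are bounded in $L^2(\mu)$. They asked whether the Riesz transform alone suffices. For $n=1$ this was shown by Mattila, Melnikov and Verdera \cite{MMV} by means of Menger curvature, and for $n=d-1$ by Nazarov, Tolsa and Volberg \cite{NToV1} by means of the maximum principle. The range $1<n<d-1$, where neither tool is available, is singled out as open in the paper of Chousionis, Garnett, Le and Tolsa on density square functions \cite{CGLT}, from which the present work started. For AD-regular measures it has recently been settled in a preprint of OpenAI \cite{Op}.

A set of finite $\HH^n$ measure may have zero lower density almost everywhere, and then the AD-regular theory does not apply to it. That boundedness of the Riesz transform still implies rectifiability is the David--L\'eger theorem \cite{Le} when $n=1$. For $n=d-1$ it was proved in \cite{NToV2}, where the part with zero lower density is handled by a theorem of Eiderman, Nazarov and Volberg \cite{ENV}, again based on the maximum principle. The remaining cases are posed as an open problem in \cite[Section 4]{ToICM}. A more precise question is to describe all the measures with bounded Riesz transform. The answer is given by the energy $\WW$ in the plane, by Azzam and Tolsa \cite{AT}, and in codimension one, by D\k{a}browski and Tolsa \cite{DT}.

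Here we answer both questions for all $n$ and $d$. The main estimate is the following.

\begin{theorem}\label{main1}
Let $\mu$ be a finite Borel measure in $\R^d$ such that $\theta_\mu(x,r)\leq\theta_0$ for all $x\in\R^d$ and $r>0$. Then
\begin{equation}\label{eqmain}
\WW(\mu)\leq C(n,d)\Bigl(\sup_{\ve>0}\|\RR_\ve\mu\|_{L^2(\mu)}^2+\theta_0^2\,\mu(\R^d)\Bigr).
\end{equation}
\end{theorem}

The converse bound for $\|\RR_\ve\mu\|^2_{L^2(\mu)}$ in terms of $\WW(\mu)+\theta_0^2\mu(\R^d)$ is due to Girela-Sarri\'on \cite{Gi}. Together, the two estimates give a characterization.

\begin{theorem}\label{main2}
For a Radon measure $\mu$ in $\R^d$ without atoms, the following are equivalent:
\begin{enumerate}
\item[(a)] The $n$-dimensional Riesz transform is bounded in $L^2(\mu)$.
\item[(b)] $\mu$ has $n$-growth, and $\WW(\mu|_B)\leq c\,\mu(B)$ for some constant $c$ and all balls $B$.
\item[(c)] Every odd kernel $k\in C^2(\R^d\setminus\{0\})$ with $|\nabla^jk(x)|\leq c\,|x|^{-n-j}$, $j=0,1,2$, defines a singular integral which is bounded in $L^2(\mu)$.
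\end{enumerate}
\end{theorem}

We also obtain the solution of the qualitative David--Semmes problem.

\begin{theorem}\label{main3}
Let $E\subset\R^d$ be a Borel set with $\HH^n(E)<\infty$ and let $\mu=\HH^n|_E$. If the Riesz transform is bounded in $L^2(\mu)$, or if $\sup_{\ve>0}|\RR_\ve\mu(x)|<\infty$ for $\mu$-a.e.\ $x$, then $E$ is $n$-rectifiable.
\end{theorem}

For AD-regular $\mu$, applying \eqref{eqmain} to the measures $\mu|_{2B}$ gives the Carleson condition for $\beta_\mu^2$. So we recover the theorems of \cite{MMV,NToV1,Op}. None of these results, nor those of \cite{ENV,DT}, is used in the proof. Our constant comes from compactness and is not explicit, and we do not treat Riesz kernels of non-integer homogeneity.

As in \cite{CGLT}, compactness leads to the measures for which the quantity under study vanishes. For the Riesz transform these are the reflectionless measures of Jaye and Nazarov \cite{JN}. As in \cite{JNRT}, our limit measures have neither upper nor lower density bounds. We do not classify them. We show that their Jones square function is finite, and the main new tool for this is a monotonicity formula for the distance $\delta(w)$ from a point $w$ to the support. Let $\pi(w)$ be the point of the support nearest to $w$, let $y$ be another point of the support, and put
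$$D=|\pi(w)-y|^2,\qquad h=|w-y|^2-\delta(w)^2\geq0.$$
Since $t^{-(n+1)/2}$ is decreasing,
\begin{equation}\label{eqidea}
2\,(w-\pi(w))\cdot K(\pi(w)-y)=\frac{h-D}{D^{(n+1)/2}}\geq\frac{h-D}{h^{(n+1)/2}}.
\end{equation}
After multiplication by $\delta^{n-d-1}dw$, the last term is an exact derivative along the rays issuing from $y$. For a reflectionless measure, the integral of the first term in $y$ is at most zero. The defect in \eqref{eqidea}, which measures the deviation from flatness, is therefore controlled by boundary terms. The Riesz transform has been evaluated at touching points before, for instance by Vihtil\"a \cite{Vih}. It is the integration over all touching balls that removes the need for a lower density.

The boundary terms are handled by a Hardy type inequality, which we prove by testing the Riesz transform against Brenier maps. This idea comes from Serre's compensated integrability \cite{Se}; see \cite{AGT} for its use with Riesz interactions. To return to the original measure we differentiate a weighted cubic energy with respect to the scale, so that no corona decomposition is needed. One step here, Lemma \ref{lemflat}(b), adapts to non-regular measures the argument of \cite{Op}, in which normalized heights converge to a solution of a fractional Laplace equation. The link between the normal part of the Riesz transform and flatness goes back to \cite{Topv}. Lemma \ref{lembessel} is a variant of the Riesz system estimates of \cite{NToV1,JNRT}.

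Section \ref{secprel} collects definitions and two auxiliary lemmas. The Hardy inequality is proved in Section \ref{sechardy}, and reflectionless measures are studied in Section \ref{secrefl}. Section \ref{secmain} contains the proof of Theorem \ref{main1}, and the other two theorems are deduced in Section \ref{seclast}.

Balls are closed, $|A|$ is the Lebesgue measure of $A$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. We omit the subscript $\mu$ when possible. We write $a\lesssim b$ for $a\leq Cb$, and $a\approx b$ if also $b\lesssim a$. Constants depend only on $n$ and $d$ unless we say otherwise.

\section{Preliminaries}\label{secprel}

Neither side of \eqref{eqmain} changes if $\R^d$ is regarded as a subspace of a larger Euclidean space. So in Sections \ref{secprel}--\ref{secmain} we assume that $d\geq n+3$. We set $\gamma=1/(4n)$.

\subsection{Reflectionless measures}

For a Radon measure $\mu$, let
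$$
P(x,r)=\int\frac{r\,d\mu(y)}{(r+|x-y|)^{n+1}},\qquad U_r(x)=\int_{B(x,r)}|x-y|^{1-n}\,d\mu(y)
$$
(so $U_r(x)=\mu(B(x,r))$ if $n=1$). For scalar or vector valued functions, let
$$
\EE(f,g)=\frac12\iint\frac{(f(x)-f(y))\cdot(g(x)-g(y))}{|x-y|^{n+1}}\,d\mu(x)\,d\mu(y),\qquad \EE(f)=\EE(f,f).
$$
We call $\mu$ \emph{admissible} if $P(0,1)<\infty$ and $\int_BU_\tau\,d\mu=O(\tau^\gamma)$ as $\tau\to0$, for each ball $B$. Measures with $n$-growth are admissible. If $V$ is an $(n-1)$-plane, $B$ has radius $r$ and $0<\tau\leq1$, then
\begin{equation}\label{eqtube}
\mu\bigl(\{y\in B:\dist(y,V)\leq\tau r\}\bigr)^2\lesssim r^{n-1}\int_BU_{\tau r}\,d\mu.
\end{equation}
This follows from Cauchy--Schwarz, after splitting the set into $C\tau^{1-n}$ pieces of diameter at most $\tau r$. In particular, admissible measures vanish on $(n-1)$-planes.

Let $\mu$ be admissible. A \emph{test function} for a ball $B$ is a Lipschitz map $\psi:\supp\mu\to\R^d$ which vanishes outside $B$ and has $\int\psi\,d\mu=0$. For such $\psi$ and any ball $B'$ containing $B$ in its interior, we put
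\begin{align*}
\langle\RR\mu,\psi\rangle&=\frac12\iint_{B'\times B'}K(x-y)\cdot(\psi(x)-\psi(y))\,d\mu(x)\,d\mu(y)\\
&\quad+\int_{\R^d\setminus B'}\Bigl(\int K(x-y)\cdot\psi(x)\,d\mu(x)\Bigr)d\mu(y).
\end{align*}
The inner integral in the last term is $O(|y|^{-n-1})$ at infinity, and the sum does not depend on $B'$.

\begin{definition}
We denote by $\osc_\mu(B)$ the least $\omega\in[0,\infty]$ such that
\begin{equation}\label{eqosc}
|\langle\RR\mu,\psi\rangle|\leq\omega\,m^2\bigl(\|\psi\|+2^{-m}\EE(\psi)^{1/2}\bigr)
\end{equation}
for all integers $m\geq1$ and all test functions $\psi$ for $B$. An admissible measure is \emph{reflectionless} if $\osc_\mu(B)=0$ for every ball $B$.
\end{definition}

Translates, dilates and multiples of reflectionless measures are reflectionless.

\subsection{Doubling pairs and the coefficients $\omega_N$}\label{subdoub}

Let $\mu$ be as in Theorem \ref{main1}, with the right side of \eqref{eqmain} finite. Let $F$ be a weak limit in $L^2(\mu)$ of a sequence $\RR_{\ve_j}\mu$ with $\ve_j\to0$. By antisymmetry, $\langle\RR\mu,\psi\rangle=\int F\cdot\psi\,d\mu$ for all test functions.

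We denote by $\DD$ the set of pairs $(x,r)\in\supp\mu\times(0,\infty)$ such that
$$\theta(x,2^kr)\leq2^{k/4}\,\theta(x,r)\quad\text{for all integers }k\geq0.$$
For $(x,r)\in\DD$, the rescaled measure $\mu_{x,r}(A)=\mu(x+rA)/\mu(B(x,r))$ satisfies
\begin{equation}\label{eqgrowth}
\mu_{x,r}(B(0,1))=1,\qquad \mu_{x,r}(B(0,R))\leq(2R)^{n+1/4}\quad\text{for }R\geq1.
\end{equation}

\begin{lemma}\label{lembessel}
For each $N\geq1$ there is a Borel function $\omega_N$ on $\DD$ such that $\osc_{\mu_{x,r}}(B(0,N))\leq\omega_N(x,r)$ and
$$\iint_\DD\omega_N(x,r)^2\,\theta(x,r)^2\,d\mu(x)\,\frac{dr}r\leq C_N\|F\|^2.$$
\end{lemma}

\begin{proof}
Constants in this proof depend on $N$. Put $t=r/\theta(x,r)$. By rescaling,
\begin{equation}\label{eqsup}
\osc_{\mu_{x,r}}(B(0,N))\,\theta(x,r)\,\mu(B(x,r))^{1/2}=\sup_{m,\psi}\frac1{m^2}\Bigl|\int F\cdot\psi\,d\mu\Bigr|,
\end{equation}
where $\psi$ is a test function for $B(x,Nr)$ with $\|\psi\|+2^{-m}(t\,\EE(\psi))^{1/2}\leq1$. For a dyadic cube $Q\subset\R^d$, let $s_Q$ be the supremum of \eqref{eqsup} over the pairs $(x,r)\in\DD$ with $x\in Q$ and $\diam Q<r\leq2\diam Q$. For these pairs we set $\omega_N(x,r)=s_Q\,\theta(x,r)^{-1}\mu(B(x,r))^{-1/2}$. We must show that $\sum_Qs_Q^2\lesssim\|F\|^2$.

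Fix $m$. For finitely many cubes $Q$ choose such a pair $(x_Q,r_Q)$ and a test function $\psi_Q$ for $B_Q=B(x_Q,Nr_Q)$ with $\|\psi_Q\|\leq1$ and $t_Q\EE(\psi_Q)\leq4^m$. Since $\sum m^{-3}<\infty$, by duality it is enough to prove
\begin{equation}\label{eqriesz}
\Bigl\|\sum a_Q\psi_Q\Bigr\|^2\lesssim m\sum a_Q^2\qquad\text{for all }a_Q\in\R.
\end{equation}
If $B_Q$ meets $B_{Q'}$ and $r_Q\leq r_{Q'}$, then $\theta(x_{Q'},r_{Q'})\lesssim(r_{Q'}/r_Q)^{1/4}\theta(x_Q,r_Q)$, and so $t_{Q'}/t_Q\gtrsim(r_{Q'}/r_Q)^{3/4}$. Hence, for each integer $k$, the balls $B_Q$ with $2^{k-1}<t_Q\leq2^k$ have bounded overlap. Let $\Psi_k$ and $A_k^2$ be the sums of $a_Q\psi_Q$ and of $a_Q^2$ over these cubes. Then $\|\Psi_k\|\lesssim A_k$ and $\EE(\Psi_k)\lesssim4^m2^{-k}A_k^2$. If $g_Q$ is the mean of a function $g$ on $B_Q$, then
$$\int_{B_Q}|g-g_Q|^2\,d\mu\lesssim t_Q\iint_{B_Q\times B_Q}\frac{|g(x)-g(y)|^2}{|x-y|^{n+1}}\,d\mu(x)\,d\mu(y).$$
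As $\psi_Q$ has mean zero, this gives $|\int\Psi_k\cdot g\,d\mu|\lesssim2^{k/2}A_k\,\EE(g)^{1/2}$. Therefore
$$\Bigl|\int\Psi_k\cdot\Psi_l\,d\mu\Bigr|\lesssim\min\bigl(1,2^{m-|k-l|/2}\bigr)A_kA_l,$$
and \eqref{eqriesz} follows by summation.
\end{proof}

\subsection{Monotone vector fields}

A map $\xi:\R^d\to\R^d$ is monotone if $(\xi(x)-\xi(y))\cdot(x-y)\geq0$ for all $x,y$.

\begin{lemma}\label{lemmono}
Let $\FF$ be a family of $N$ dyadic cubes of side $\rho$. There are a monotone map $\xi$ with $|\xi|\lesssim N^{1/n}\rho$ and $|\nabla\xi|\lesssim N^{1/n}$, and $(n-1)$-dimensional subspaces $V_Q$, $Q\in\FF$, such that
$$(\xi(x)-\xi(y))\cdot(x-y)\geq\dist(x-y,V_Q)^2\quad\text{for }x,y\in Q.$$
\end{lemma}

\begin{proof}
Let $p:\R^d\to\R^n$ be one of the $\binom dn$ coordinate projections, let $A=\bigcup_{Q\in\FF}p(Q)$, and let $A^*$ be the ball of $\R^n$ centered at $0$ with the same volume as $A$. By Brenier's theorem \cite{Br}, there is a convex function $\vphi$ whose gradient pushes Lebesgue measure on $A$ to Lebesgue measure on $A^*$. Replacing $\vphi$ by the supremum of its affine minorants with slope in $A^*$, we may assume that $|\nabla\vphi|\lesssim N^{1/n}\rho$ on all of $\R^n$.

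For $Q\in\FF$ and any $v\in\R^n$, the set where $|\nabla\vphi-v|\leq c\rho$ occupies at most half of $p(Q)$ if $c$ is small. So, by the Poincar\'e inequality for functions of bounded variation, the positive semidefinite matrix $M_{p,Q}=\rho^{-n}\,\nabla^2\vphi(p(Q))$ has trace $\gtrsim1$. Here $\nabla^2\vphi$ is the Hessian measure. Let $\vphi_p$ be the convolution of $\vphi$ with a nonnegative mollifier at scale $\rho$ which is $\gtrsim\rho^{-n}$ on $[-\rho,\rho]^n$. Then $\nabla^2\vphi_p\gtrsim M_{p,Q}$ on $p(Q)$.

The map $\xi=\sum_p\nabla(\vphi_p\circ p)$ is monotone, satisfies the two size bounds, and $\nabla\xi\gtrsim M_Q:=\sum_pp^*M_{p,Q}\,p$ on $Q$. By the Cauchy--Binet formula, each $n$-dimensional subspace is mapped onto $\R^n$ by some $p$ with uniformly bounded inverse. So it contains a unit vector $v$ with $M_Qv\cdot v\gtrsim1$. Thus all but at most $n-1$ eigenvalues of $M_Q$ are $\gtrsim1$. We let $V_Q$ be spanned by the eigenvectors of the $n-1$ smallest ones, and multiply $\xi$ by a large constant.
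\end{proof}

\section{Small oscillation of the Riesz transform implies non-concentration}\label{sechardy}

In the next two lemmas $\mu$ is admissible, $B=B(0,R)$ with $R\geq1$, $\omega=\osc_\mu(B)<\infty$, and $0<\tau\leq1$. The constants may depend on $R$ and on an upper bound for $P(0,1)$.

\begin{lemma}\label{lemhardy}
If $g$ is Lipschitz on $\supp\mu$ and vanishes outside $B$, then
\begin{equation}\label{eqhardy}
\int|g|^2\,U_\tau\,d\mu\lesssim\tau^\gamma\bigl(\EE(g)+\|g\|^2+\omega^2\|g\|_\infty^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Replacing $g$ by $|g|$, we assume that $g\geq0$. Let $Y$ be the bracket in \eqref{eqhardy}, let $X=\int g^2U_{4R}\,d\mu<\infty$, and let $\sigma=g\mu$. For dyadic $\rho\leq1$ put
$$S(\rho)=\rho^{1-n}\sum_{\ell(Q)=\rho}\sigma(Q)^2,$$
where the sum runs over the dyadic cubes of side $\rho$. By Cauchy--Schwarz, those with $\mu(Q)<\rho^{n-1/2}$ contribute at most $\rho^{1/2}\|g\|^2$. The other cubes which meet $B$ form a family $\FF$ with at most $C\rho^{1/2-n}$ members. Lemma \ref{lemmono} gives a monotone map $\xi$ with $|\xi|\lesssim\rho^{2\gamma}$ and $|\nabla\xi|\lesssim\rho^{2\gamma-1}$. After subtracting a constant from $\xi$, which preserves these bounds, $\psi=g^2\xi$ is a test function for $B$. We have
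\begin{equation}\label{eqsplit}
\psi(x)-\psi(y)=g(x)g(y)\bigl(\xi(x)-\xi(y)\bigr)+\bigl(g(x)-g(y)\bigr)\bigl(g(x)\xi(x)+g(y)\xi(y)\bigr).
\end{equation}
Hence $\EE(\psi)^{1/2}\lesssim\rho^{2\gamma-1}\|g\|_\infty(X+\EE(g))^{1/2}$, while $\|\psi\|\lesssim\rho^{2\gamma}\|g\|_\infty\|g\|$. Taking $2^{-m}=\rho/2$ in \eqref{eqosc}, we get $|\langle\RR\mu,\psi\rangle|\lesssim\rho^\gamma(X+Y)$.

Now insert \eqref{eqsplit} in the definition of $\langle\RR\mu,\psi\rangle$, with $B'=2B$. The last term of \eqref{eqsplit} contributes $O(\rho^{2\gamma}\EE(g)^{1/2}X^{1/2})$, and the integral over $\R^d\setminus2B$ is $O(\rho^{2\gamma}\|g\|^2)$. Thus
\begin{equation}\label{eqvirial}
\iint K(x-y)\cdot(\xi(x)-\xi(y))\,d\sigma(x)\,d\sigma(y)\lesssim\rho^\gamma(X+Y).
\end{equation}

Let $\lambda<1$ be dyadic. The integrand in \eqref{eqvirial} is nonnegative, and it is $\gtrsim\lambda^2\rho^{1-n}$ when $x,y\in Q\in\FF$ and $\dist(x-y,V_Q)>\lambda\rho$. The remaining pairs of $Q\times Q$ join each dyadic subcube of side $\lambda\rho$ to at most $C_0\lambda^{1-n}$ such subcubes, with $C_0=C_0(n,d)$. Therefore
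$$S(\rho)\leq C\lambda^{-2}\rho^\gamma(X+Y)+C_0\,S(\lambda\rho).$$
Fix $\lambda$ with $C_0\lambda^\gamma\leq1/2$. Since $\sup_\rho\rho^{-\gamma}S(\rho)$ is finite by admissibility, we deduce that $S(\rho)\lesssim\rho^\gamma(X+Y)$.

The identity $g(x)^2+g(y)^2=2g(x)g(y)+(g(x)-g(y))^2$ now gives
$$\int g^2U_\tau\,d\mu\lesssim\sum_{\rho\leq\tau}S(\rho)+\tau^2\EE(g)\lesssim\tau^\gamma(X+Y).$$
Finally, $X\leq\int g^2U_\tau\,d\mu+C_\tau\|g\|^2$. Using this with a small fixed $\tau$ we get $X\lesssim Y$.
\end{proof}

We will use the cutoff function $\zeta_R(x)=(1-|x|/R)_+^{8n^2+1}$.

\begin{lemma}\label{lemcut}
Let $\zeta=\zeta_R$. For every Lipschitz function $f$,
\begin{multline}\label{eqcut}
\iint_{|x-y|\leq\tau}\frac{(\zeta(x)-\zeta(y))^2\,|f(x)|\,|f(y)|}{|x-y|^{n+1}}\,d\mu(x)\,d\mu(y)\\
\lesssim\tau^{\gamma/2}\Bigl(\EE(\zeta f)+\int_{2B}|f|^2\,d\mu+\omega^2\sup_B|f|^2\Bigr).
\end{multline}
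Moreover,
\begin{equation}\label{eqdiffuse}
\int_{\frac12B}U_\tau\,d\mu\lesssim\tau^\gamma\bigl(\mu(2B)+\omega^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $|x-y|\leq\rho\leq1$. According to whether or not one of $1-|x|/R$ and $1-|y|/R$ exceeds $2\rho^{\gamma/4}$, we find
$$(\zeta(x)-\zeta(y))^2\lesssim\rho^2\bigl(\rho^{-\gamma/2}\zeta(x)\zeta(y)+\rho^n\bigr).$$
So the pairs with $\rho/2<|x-y|\leq\rho$ contribute to \eqref{eqcut} at most a constant times $\rho^{-\gamma/2}\int|\zeta f|^2U_\rho\,d\mu+\rho\int_{2B}|f|^2d\mu$. We apply \eqref{eqhardy} and sum over $\rho=2^{-k}\tau$.

For $f=1$, \eqref{eqcut} gives $\EE(\zeta)\leq C\tau^{\gamma/2}(\EE(\zeta)+\omega^2)+C_\tau\mu(2B)$. Hence $\EE(\zeta)\lesssim\mu(2B)+\omega^2$, and \eqref{eqdiffuse} follows from \eqref{eqhardy} with $g=\zeta$.
\end{proof}

\begin{coro}\label{corefl}
Let $\mu\neq0$ be reflectionless, $x\in\R^d$, $r>0$ and $0<\tau\leq1$.
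\begin{enumerate}
\item[(a)] If $g$ is Lipschitz on $\supp\mu$ and vanishes outside $B(x,r)$, then
$$\int g^2\,U_{\tau r}\,d\mu\lesssim\tau^\gamma\bigl(r^2\EE(g)+rP(x,r)\|g\|^2\bigr).$$
\item[(b)] $\int_{B(x,r)}U_{2\tau r}\,d\mu\lesssim\tau^\gamma\,rP(x,r)\,\mu(B(x,4r))$.
\item[(c)] If $P(x,r)\leq A\,\theta(x,r)$, then the covariance matrix of the normalized restriction of $\mu$ to $B(x,r)$ has at least $n$ eigenvalues $\geq c(A)r^2$, with $c(A)>0$.
\end{enumerate}
\end{coro}

\begin{proof}
For (a) and (b), rescale $B(x,r)$, respectively $B(x,2r)$, to the unit ball, multiply $\mu$ by a constant so that $P(0,1)=1$, and use \eqref{eqhardy} and \eqref{eqdiffuse}. In case (c), (b) and \eqref{eqtube} give $\tau=\tau(A)$ such that the $\tau r$-neighborhood of any $(n-1)$-plane carries at most half of the mass of $B(x,r)$. This implies the claim.
\end{proof}

\begin{lemma}\label{lemcompact}
Let $\mu_j$ be admissible measures which satisfy \eqref{eqgrowth} and $\osc_{\mu_j}(B(0,j))\leq1/j$. Then a subsequence converges weakly to a reflectionless measure $\mu$ with $\mu(B(0,1))\geq1$.
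\end{lemma}

\begin{proof}
By \eqref{eqgrowth}, a subsequence has a weak limit $\mu$ with $\mu(B(0,1))\geq1$ and $P_\mu(0,1)<\infty$. For each $R$, \eqref{eqdiffuse} holds for $\mu_j$ uniformly in $j\geq R$. So $\mu$ is admissible, by lower semicontinuity.

Extend a test function $\psi$ for $\mu$ to a compactly supported Lipschitz map on $\R^d$. There are vectors $c_j\to0$ such that $\psi_j=\psi-c_j\zeta_2$ has mean zero for $\mu_j$. By \eqref{eqdiffuse}, $\EE_{\mu_j}(\psi_j)$ is bounded, and so $\langle\RR\mu_j,\psi_j\rangle\to0$. In this pairing the region $|x-y|\leq\tau$ contributes $O(\tau^\gamma)$ and the region $|y|>R$ contributes $O(R^{-3/4})$, uniformly for large $j$. The rest converges by weak convergence. Hence $\langle\RR\mu,\psi\rangle=0$.
\end{proof}

\section{Reflectionless measures have finite square function}\label{secrefl}

This section is devoted to the next result.

\begin{theorem}\label{teorefl}
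Let $\mu\neq0$ be reflectionless. Then:
\begin{enumerate}
\item[(a)] $\displaystyle\int_0^1\frac{\beta(x,r)^2}{\theta(x,r)}\,\frac{dr}r<\infty$ for $\mu$-a.e.\ $x$.
\item[(b)] $\displaystyle\inf_{0<r\leq1}\int_AP(x,r)\,d\mu(x)>0$ for every Borel set $A$ with $\mu(A)>0$.
\end{enumerate}
\end{theorem}

We write $E=\supp\mu$ and $\delta(w)=\dist(w,E)$, and we assume that $0\in E$. Let $\pi(w)$ be a Borel choice of a point of $E$ nearest to $w$. Recall that $\nabla\delta=(w-\pi)/\delta$ almost everywhere outside $E$.

\subsection{The renormalized transform}

Let $K_r(x)=x/(r^2+|x|^2)^{(n+1)/2}$. Fix a continuous compactly supported function $\chi_0$ with $\int\chi_0\,d\mu=1$. For a vector $v$ put $c(y)=K_1(-y)+v\chi_0(y)$, and for $x$ in the interior of a ball $B$ put
$$X_B(x)=\int\bigl(\chi_{\R^d\setminus B}(y)K(x-y)-c(y)\bigr)\,d\mu(y).$$
We choose $v$ so that
\begin{equation}\label{eqrefl}
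\frac12\iint_{B\times B}K(x-y)\cdot(\psi(x)-\psi(y))\,d\mu(x)\,d\mu(y)+\int\psi\cdot X_B\,d\mu=0
\end{equation}
for every ball $B$ and every Lipschitz $\psi:E\to\R^d$ supported in the interior of $B$. This is possible because the left side is independent of $B$, linear in $\psi$, and zero when $\int\psi\,d\mu=0$. We also set
$$R_r(x)=\int\bigl(K_r(x-y)-c(y)\bigr)\,d\mu(y).$$
The usual kernel estimates give
\begin{equation}\label{eqkernel}
|R_r(x)-X_{B(x,s)}(x')|\lesssim P(x,r)\quad\text{if }s\approx r\text{ and }|x'-x|\leq s/2.
\end{equation}

\begin{lemma}\label{lemcotlar}
For $x\in E$ and $r>0$ we have $|R_r(x)|+|X_{B(x,r)}(x)|\lesssim P(x,r)$.
\end{lemma}

\begin{proof}
By \eqref{eqkernel} and the continuity of $R_r$, it suffices to bound $R_r(x)$ for $\mu$-a.e.\ $x$. Suppose first that
\begin{equation}\label{eqdoub}
\mu(B(x,16r))\leq16^{d+1}\mu(B(x,r)).
\end{equation}
Apply \eqref{eqrefl} with $B=B(x,4r)$ and $\psi$ equal to a unit vector times a $1/r$-Lipschitz function between $\chi_{B(x,r)}$ and $\chi_{B(x,2r)}$. By Corollary \ref{corefl}(b), the double integral is $O(P(x,r)\mu(B(x,r)))$. With \eqref{eqkernel}, this gives the bound.

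In general, let $r_j=16^{-j}r$. For $\mu$-a.e.\ $x$ the lower $d$-dimensional density of $\mu$ is positive, so there is a first $k\geq1$ such that $r_k$ satisfies \eqref{eqdoub}. For $j\leq k$ we have $\theta(x,r_j)\lesssim16^{-2j}P(x,r)$, and hence $P(x,r_j)\lesssim16^{-j}P(x,r)$. By \eqref{eqkernel},
$$|R_r(x)|\leq|R_{r_k}(x)|+C\sum_{j\leq k}P(x,r_j)\lesssim P(x,r).$$
\end{proof}

\subsection{Estimates at nearest points}

For $w\notin E$ and $x=\pi(w)$, the function
$$h_w(y)=|w-y|^2-\delta(w)^2=|x-y|^2+2(w-x)\cdot(x-y)$$
is nonnegative on $E$. We write $a^\pm=\max(\pm a,0)$.

\begin{lemma}\label{lemtouch}
Let $w\notin E$, $x=\pi(w)$, $r_0>0$ and $B=B(x,r_0)$. Put $\Xi_0=2(w-x)\cdot X_B(x)$ and
$$\Xi(r)=\int_B\frac{h_w(y)\,d\mu(y)}{(r+|x-y|)^{n+1}},\qquad V(r)=\int_B\frac{d\mu(y)}{(r+|x-y|)^{n-1}}.$$
For every $\ve>0$ there are arbitrarily small $r>0$ such that
\begin{equation}\label{eqtouch}
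\Xi(r)+\Xi_0^+\lesssim V(r)+\Xi_0^-+\ve.
\end{equation}
\end{lemma}

\begin{proof}
For $r<r_0$ we have
\begin{equation}\label{eqXi}
2(w-x)\cdot X_{B(x,r)}(x)=\Xi_0+\int_{B\setminus B(x,r)}\frac{h_w(y)-|x-y|^2}{|x-y|^{n+1}}\,d\mu(y).
\end{equation}
Suppose that $P(x,r)\to0$ along a sequence of radii tending to $0$. Along this sequence the left side of \eqref{eqXi} tends to $0$ by Lemma \ref{lemcotlar}, and so does the contribution of $B(x,r)$ to $\Xi(r)$. This gives \eqref{eqtouch}.

Suppose now that $\liminf_{r\to0}P(x,r)>0$. Since
$$P(x,r^{n+2})\leq r^{-n(n+2)}\mu(B(x,r))+O(r),$$
we have $\mu(B(x,r))\geq c_x\,r^p$ for small $r$, where $p=n(n+2)$ and $c_x>0$. Let
$$q(y)=h_w(y)+|x-y|^2,\qquad \phi_t=(1-q/t)_+,\qquad r=\sqrt t<r_0/2.$$
On $E$ we have $0\leq\phi_t\leq\chi_{B(x,r)}$. Put
$$A_0(t)=\int\phi_t\,d\mu,\qquad A_1(t)=\int\phi_t(y)\int_B|y-z|^{1-n}\,d\mu(z)\,d\mu(y),$$
$$A_2(t)=\frac12\iint_{B\times B}\frac{(\phi_t(y)-\phi_t(z))(q(z)-q(y))}{|y-z|^{n+1}}\,d\mu(y)\,d\mu(z).$$
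As $q(y)=O(|x-y|)$ near $x$, the ratio $A_0(t)/t^p$ is bounded below as $t\to0$.

Apply \eqref{eqrefl} to $\psi=-\phi_t\nabla q$. Since $\nabla q(y)\cdot(z-y)=q(z)-q(y)-2|y-z|^2$ and $\nabla q(x)=2(x-w)$, we obtain
\begin{equation}\label{eqA}
A_2(t)+(\Xi_0+o(1))A_0(t)=2A_1(t)\qquad\text{as }t\to0.
\end{equation}
The numerator in $A_2(t)$ is at least $t(\phi_t(y)-\phi_t(z))^2$, and so
$$t\,\EE(\phi_t)\lesssim A_2(t)+rP(x,r)A_0(t).$$
Note also that $rP(x,r)\leq V(r)+o(1)$, that $\phi_{t/2}\leq4\phi_t^2$ on $E$, and that
$$\int_B|y-z|^{1-n}\,d\mu(z)\leq U_{\tau r}(y)+C_\tau V(r)\quad\text{for }y\in B(x,r).$$
Write $\Upsilon(t)=V(r)+\Xi_0^-+\ve$. These facts, \eqref{eqA} and Corollary \ref{corefl}(a) with $g=\phi_t$ show that, for $0<\tau\leq1$ and all small $t$,
$$A_1(t/2)\leq C\tau^\gamma A_1(t)+C_\tau\Upsilon(t)A_0(t).$$
Choose $\tau$ and then $\Lambda$, depending on $n$ and $d$, with $C\tau^\gamma+C_\tau/\Lambda\leq2^{-p-1}$. If we had $A_1>\Lambda\Upsilon A_0$ for all small $t$, then $A_1(t)$, and hence $A_0(t)$, would be $O(t^{p+1})$, which is false. So $A_1\leq\Lambda\Upsilon A_0$ for arbitrarily small $t$, and for these values \eqref{eqA} gives $A_2/A_0+\Xi_0^+\lesssim\Upsilon$.

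Finally, the points $z$ with $q(z)\geq2t$ contribute at most $2A_2(t)/A_0(t)$ to $\Xi(r)$, and the others at most $2V(r)$.
\end{proof}

For $w\notin E$, let
$$M(w)=P(w,\delta(w))+\sup_{0<r\leq\delta(w)}\Bigl(\frac r{\delta(w)}\Bigr)^{1-\gamma}\theta(\pi(w),r).$$

\begin{lemma}\label{lemM}
If $w_0\notin E$ and $B_0=B(w_0,\delta(w_0)/2)$, then
$$\int_{B_0}M(w)\,dw\lesssim P(w_0,\delta(w_0))\,|B_0|.$$
\end{lemma}

\begin{proof}
We normalize so that $\delta(w_0)=P(w_0,1)=1$. Let $w\in B_0$ and $x=\pi(w)$. We use Lemma \ref{lemtouch} with $r_0=\delta(w)$ and $\ve=1$. By Lemma \ref{lemcotlar}, $|\Xi_0|\lesssim1$. So there are $r_j\to0$ such that
$$\Xi(r_j)\lesssim V(r_j)+1\lesssim M_j+1,\qquad\text{where }M_j=\sup_{r_j\leq r\leq r_0}r^{1-\gamma}\theta(x,r).$$
Suppose that $M_j\geq1$, and take $s\in[r_j,r_0]$ with $M_j\leq2s^{1-\gamma}\theta(x,s)$. Then $\theta(x,s)\gtrsim1$ and $\theta(x,r)\leq2\theta(x,s)$ for $s\leq r\leq r_0$, so $P(x,s)\lesssim\theta(x,s)$. Let $Q$ be the dyadic cube containing $x$ with side $\ell\in(s/2,s]$, and let $B_Q$ be the concentric ball of radius $3\sqrt d\,\ell$. Then $B_Q$ satisfies the hypothesis of Corollary \ref{corefl}(c) with $A\lesssim1$, and $M_j\lesssim\ell^{1-\gamma-n}\mu(B_Q)$. Since $\int_{B_Q}h_w\,d\mu\lesssim\ell^{n+1}(\Xi(r_j)+1)$, we have
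\begin{equation}\label{eqthin}
\int_{B_Q}h_w\,d\mu\leq C\ell^{2-\gamma}\mu(B_Q).
\end{equation}

For a cube $Q$ obtained in this way, let $W_Q$ be the set of all $w\in B_0$ which satisfy \eqref{eqthin}. If $w,w'\in W_Q$, then $h_w-h_{w'}$ is affine with gradient $2(w'-w)$. Since $h_w,h_{w'}\geq0$ on $E$,
$$\int_{B_Q}|(w-w')\cdot(y-y_Q)|\,d\mu(y)\lesssim\ell^{2-\gamma}\mu(B_Q),$$
where $y_Q$ is the center of mass of $\mu|_{B_Q}$. By Corollary \ref{corefl}(c), there is an $n$-dimensional subspace such that the left side is $\gtrsim\ell\,|w-w'|\,\mu(B_Q)$ whenever $w-w'$ belongs to it. The slices of $W_Q$ parallel to this subspace thus have diameter $\lesssim\ell^{1-\gamma}$, and $|W_Q|\lesssim\ell^{n(1-\gamma)}$.

All our cubes lie in a fixed multiple of $B_0$, and $M(w)\lesssim1+\sup_jM_j$. As $(n+1)\gamma\leq1/2$, we conclude that
$$\int_{B_0}M\,dw\lesssim1+\sum_Q\ell(Q)^{1-(n+1)\gamma}\mu(B_Q)\lesssim1.$$
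\end{proof}

\begin{lemma}\label{lemsign}
For $w\notin E$ and $0<r\leq\delta=\delta(w)$,
$$(w-\pi(w))\cdot R_r(\pi(w))\leq C\,(r/\delta)^\gamma\,\delta\,M(w).$$
\end{lemma}

\begin{proof}
Let $x=\pi(w)$. We may assume that $M(w)<\infty$, so that $U_s(x)\to0$ as $s\to0$. By \eqref{eqXi}, $2(w-x)\cdot X_{B(x,s)}(x)$ has a limit $\Xi_*\in(-\infty,\infty]$ as $s\to0$. Lemma \ref{lemtouch} gives $\Xi_0^+\lesssim U_{r_0}(x)+\Xi_0^-$ for every $r_0$, and letting $r_0\to0$ we find that $\Xi_*\leq0$. Since $h_w\geq0$,
\begin{align*}
2(w-x)\cdot R_r(x)&=\Xi_*+\int\Bigl(\frac{|x-y|^2-h_w(y)}{|x-y|^{n+1}}-\frac{|x-y|^2-h_w(y)}{(r^2+|x-y|^2)^{(n+1)/2}}\Bigr)d\mu(y)\\
&\leq C\int|x-y|^{1-n}\min\Bigl(1,\frac{r^2}{|x-y|^2}\Bigr)d\mu(y)\leq C(r/\delta)^\gamma\,\delta\,M(w).
\end{align*}
\end{proof}

\subsection{The monotonicity formula}

Let $\alpha=d-n-1\geq2$ and $\vphi(w)=(1+|w|)^{-3d}$. Put
$$\Omega(w,y)=\frac{\bigl(\nabla\delta(w)\cdot(\pi(w)-y)\bigr)^2}{\delta(w)^\alpha},\qquad
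\MM(s)=s^{n-d}\int_{\{\delta<s\}}\vphi(w)P(w,s)\,dw,$$
with $\Omega(w,y)=0$ for $w\in E$. In the rest of this section constants may depend on $\mu$.

\begin{lemma}\label{lemformula}
We have $\liminf_{s\to0}\MM(s)<\infty$ and
$$\iint\frac{\Omega(w,y)}{|w-y|^{n+3}}\,\vphi(w)\,dw\,d\mu(y)<\infty.$$
\end{lemma}

\begin{proof}
\emph{Step 1. The pointwise identity.}
For $y\in E$ we consider the following functions of $w$:
$$\rho=|w-y|\geq\delta,\qquad D=|\pi-y|^2,\qquad h=\rho^2-\delta^2.$$
Outside $E$ they satisfy, almost everywhere,
\begin{equation}\label{eqhD}
h-D=2\delta\,\nabla\delta\cdot(\pi-y),\qquad (w-y)\cdot\nabla\delta=\delta+\frac{h-D}{2\delta}.
\end{equation}
Let $k(t)=t^{-(n+1)/2}$ and $0<\tau\leq1/2$. Set $T=0$ for $w\in E$, and otherwise
$$T=\frac{h-D}{2\delta^{\alpha+2}}\bigl(k(D+\tau\delta^2)-k(h+\tau\delta^2)\bigr).$$
Both arguments of $k$ lie between $\tau\rho^2/2$ and $5\rho^2$. So, with $c>0$ independent of $\tau$,
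\begin{equation}\label{eqT}
c\,\Omega\,\rho^{-n-3}\leq T\leq C_\tau\,\delta^{-\alpha}\rho^{-n-1}.
\end{equation}
For $\ve>0$, let $\delta_\ve=\max(\delta,\ve)$, $\Gamma=-\delta_\ve^{-\alpha}/\alpha$, and
$$\Psi=\int_{\rho/2}^\delta k\bigl(\rho^2-(1-\tau)s^2\bigr)\,\chi_{\{s>\ve\}}\,\frac{ds}{s^{\alpha+1}},\qquad Z=(w-y)\Psi-\Gamma\,c(y).$$
The integral is oriented. The field $Z$ is locally Lipschitz in $w$. As a function of $(\rho,\delta,\ve)$, $\Psi$ is homogeneous of degree $-d$. So Euler's identity and \eqref{eqhD} give
$$\dv_w\bigl((w-y)\Psi\bigr)=-\ve\,\partial_\ve\Psi+\chi_{\{\delta>\ve\}}\,\frac{h-D}{2\delta^{\alpha+2}}\,k(h+\tau\delta^2).$$
Since $\nabla\Gamma=\chi_{\{\delta>\ve\}}\delta^{-\alpha-2}(w-\pi)$, we obtain, for a.e.\ $w$,
\begin{multline}\label{eqformula}
\nabla\Gamma\cdot\bigl(K_{\sqrt\tau\delta}(\pi-y)-c(y)\bigr)=\chi_{\{\delta>\ve\}}T+\dv_wZ\\
+\ve^{-\alpha}k\bigl(\rho^2-(1-\tau)\ve^2\bigr)\bigl(\chi_{\{\delta<\ve<\rho/2\}}-\chi_{\{\rho/2<\ve<\delta\}}\bigr).
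\end{multline}

Let $\Psi^+$ be the value of $\Psi$ for $\ve=0$ when $\rho<2\delta$, and zero otherwise. If $\rho\geq2\delta_\ve$, then $\Psi=\Gamma\rho^{-n-1}(1+O(\delta_\ve/\rho))$. If $\rho<2\delta_\ve$, then $0\leq\Psi\leq\chi_{\{\delta>\ve\}}\Psi^+$. Hence
\begin{equation}\label{eqZ}
\bigl|Z-\Gamma\,\bigl(K_{\delta_\ve}(\pi-y)-c(y)\bigr)\bigr|\lesssim\frac{\delta_\ve^{1-\alpha}}{(\delta_\ve+\rho)^{n+1}}+\chi_{\{\delta>\ve\}}\,\delta\,\Psi^+.
\end{equation}

\emph{Step 2. Integration.}
Let $G_\ell(s)=s^{d+1}/(\ell^{d+1}+s^{d+1})$. Fix $0<\ell\leq1$ and write $G=G_\ell$. Note that $sG'(s)\lesssim G(s)$. We integrate \eqref{eqformula} against $\vphi\,dw$, moving the divergence onto $\vphi$. Then we integrate against $d\mu(y)$, and finally against the probability measure $G'(\ve)\,d\ve$. The result is
\begin{equation}\label{eqI}
I_0=I_1+I_2+I_3-I_4,
\end{equation}
where $I_3,I_4\geq0$ come from the two indicators in the last line of \eqref{eqformula}, and
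$$I_0=\int\vphi\,\frac{G(\delta)}{\delta^{\alpha+2}}\,(w-\pi)\cdot R_{\sqrt\tau\delta}(\pi)\,dw,\qquad I_1=\iint\vphi\,G(\delta)\,T\,d\mu\,dw,$$
$$I_2=-\iiint\nabla\vphi\cdot Z\,d\mu\,dw\,G'(\ve)\,d\ve.$$
For fixed $\tau$ and $\ell$ all these integrals converge absolutely. This follows from \eqref{eqT}, \eqref{eqZ}, the bound $\delta\leq|w|$, and
$$P(w,s)\lesssim\max(s,s^{-n})\,(1+|w|)^{n+1}.$$
The last estimate also gives $\MM(s)\lesssim\max(s^{-\alpha},s^{-d})$. In particular
$$\overline\MM(\ell)=\int_0^\infty\MM(s)\,G_\ell'(s)\,ds$$
is finite and continuous for $\ell>0$. Below, implicit constants are independent of $\tau$ and $\ell$. We will use that
$$\NN(s):=s^{-d}\int_{\{\delta<s\}}\vphi(w)\,\mu(B(w,2s))\,dw\lesssim\min(1,\MM(s)),$$
where for $s\leq1$ the bound by $1$ follows from Fubini's theorem.

\emph{Step 3. Estimate of $\Psi^+$.}
Let $\rho<2\delta$ and $0<\lambda\leq1/4$. A change of variables gives
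$$\Psi^+\lesssim\delta^{-\alpha-2}\int_{h+\tau\delta^2}^{4\delta^2}k(t)\,dt.$$
If $h+\tau\delta^2<\lambda D$, then $T\gtrsim\delta^{-\alpha-2}D\,k(h+\tau\delta^2)$. So the range $t<\lambda D$ contributes at most $C\lambda T$, and
$$\Psi^+\leq C\lambda T+C_\lambda\,\delta^{-d}\bigl(\delta/|\pi-y|\bigr)^{n-1+\gamma/2}.$$
The $\mu$-integral of $(\delta/|\pi-y|)^{n-1+\gamma/2}$ over $B(\pi,\lambda'\delta)$ is $\lesssim(\lambda')^{\gamma/2}\delta^nM(w)$ for $\lambda'\leq1$. Taking $\lambda'$ small and renaming $\lambda$, we get for every $\lambda>0$
$$\int\Psi^+\,d\mu\leq\lambda\int T\,d\mu+\lambda\,\delta^{n-d}M(w)+C_\lambda\,\delta^{-d}\mu(B(w,2\delta)).$$

Let $g(s)$ be either $sG'(s)$ or $\min(s,1)G(s)$. The functions $\vphi$ and $g(\delta)$ vary by bounded factors on each ball $B(w_0,\delta(w_0)/2)$. By Lemma \ref{lemM} and a Whitney covering of $\R^d\setminus E$,
$$\int\vphi\,g(\delta)\,\delta^{n-d}M\,dw\lesssim\int\vphi\,g(\delta)\,\delta^{n-d}P(w,\delta)\,dw\lesssim\int_0^\infty\MM(s)\,g(s)\,\frac{ds}s.$$
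For the second inequality one integrates over $\delta<s<2\delta$. The term with $\mu(B(w,2\delta))$ is compared with $\NN$ in the same way. Thus
\begin{equation}\label{eqPsi}
\iint\vphi\,g(\delta)\,\Psi^+\,d\mu\,dw\lesssim\lambda I_1+\int_0^\infty\bigl(\lambda\MM(s)+C_\lambda\NN(s)\bigr)\,g(s)\,\frac{ds}s.
\end{equation}

\emph{Step 4. Conclusion.}
By Lemmas \ref{lemsign} and \ref{lemM}, $I_0\leq C_\ell\,\tau^{\gamma/2}$. Since
$$P(w,\ve)\leq\ve\int_{\rho>2\ve}\rho^{-n-1}\,d\mu+\ve^{-n}\mu(B(w,2\ve)),$$
we have $I_3\geq\overline\MM(\ell)-C$. In $I_4$ we have $\delta/2<\ve<\delta$, so \eqref{eqPsi} with $g=sG'$ gives
$$I_4\lesssim\lambda I_1+\lambda\overline\MM(\ell)+C_\lambda.$$
By \eqref{eqZ} and Lemma \ref{lemcotlar},
$$\Bigl|\int Z\,d\mu\Bigr|\lesssim\delta_\ve^{-\alpha}P(w,\delta_\ve)+\chi_{\{\delta>\ve\}}\,\delta\int\Psi^+\,d\mu.$$
Moreover $|\nabla\vphi|\lesssim\vphi/(1+\delta)$. The first term above contributes to $I_2$ at most $C\int G\MM\,ds$, as one sees by separating the cases $\delta<\ve$ and $\delta>\ve$. For the second we use \eqref{eqPsi} with $g=\min(s,1)G$. This gives
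$$|I_2|\lesssim\lambda I_1+C_\lambda\int_0^\infty G(s)\MM(s)\,ds.$$
Now $\int_1^\infty\MM\,ds\lesssim1$, and $G_\ell(s)\lesssim\int_\ell^2G_t'(s)\,dt$ for $s\leq1$. Inserting these estimates in \eqref{eqI} with $\lambda$ small, we arrive at
$$I_1+\overline\MM(\ell)\leq C+C\int_\ell^2\overline\MM(t)\,dt+C_\ell\,\tau^{\gamma/2}.$$
Use the lower bound in \eqref{eqT} and let $\tau\to0$. Gronwall's inequality shows that $\overline\MM$ is bounded on $(0,1]$, which gives the first assertion. The second one follows on letting $\ell\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{teorefl}}

To pass from $\Omega$ to approximation by planes, we need to know that the vectors $\nabla\delta$ cannot all be orthogonal to an $(n+1)$-dimensional subspace. We write $\Pi_V$ for the orthogonal projection onto $V$.

\begin{lemma}\label{lemfibre}
If $x\in E$, $0<\ve\leq r$, and $V$ is a subspace of dimension $n+1$, then
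$$r^{n+1}\lesssim\int_{B(x,12r)}\Bigl(\chi_{\{\delta>0\}}\frac{|\Pi_V\nabla\delta|^2}{\delta^\alpha}+\frac{\chi_{\{\delta<\ve\}}}{\ve^\alpha}\Bigr)\,dw.$$
\end{lemma}

\begin{proof}
For $w_0\in(x+V)\cap B(x,r)$, the fiber $w_0+V^\perp$ has dimension $\alpha$. It is enough to show that the integral over almost every such fiber is $\gtrsim1$. Let $w_1$ minimize $\delta(w)+\frac1{10}|w-w_0|$ on the fiber, and let $s=\delta(w_1)$. Then $s\leq r$, $|w_1-w_0|\leq10r$, and $\delta(w)\geq s-\frac1{10}|w-w_1|$ on the fiber.

If $s=0$, the second term of the integrand gives the bound. If $s>0$, let $w$ be a point of the fiber with $|w-w_1|\leq s/100$ at which $\delta$ is differentiable. The point $w'=w-\delta(w)\Pi_{V^\perp}\nabla\delta(w)$ belongs to the fiber, so
$$0.8\,s\leq\delta(w')\leq|w'-\pi(w)|=\delta(w)\,|\Pi_V\nabla\delta(w)|.$$
Thus $|\Pi_V\nabla\delta(w)|\geq1/2$ and $\delta(w)\approx s$, and the first term gives the bound.
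\end{proof}

Let $\mathsf g_r(x)=(2\pi r^2)^{-d/2}e^{-|x|^2/2r^2}$. For a finite measure $\sigma$, put
$$b_\sigma(z,r)=\frac1{r^2}\inf_L\int\dist(y,L)^2\,\mathsf g_r(z-y)\,d\sigma(y).$$

\begin{lemma}\label{lemb}
If $\sigma\neq0$ is the restriction of $\mu$ to a bounded Borel set, then
$$\int_0^1\!\!\int b_\sigma(z,r)\,dz\,\frac{dr}r<\infty.$$
\end{lemma}

\begin{proof}
Fix $z$ and $\ve\leq r\leq1$. Let $\lambda_1\geq\dots\geq\lambda_d$ be the eigenvalues of the matrix of second moments of $\mathsf g_r(z-\cdot)\sigma$ about its center of mass, and let $V$ be spanned by the first $n+1$ eigenvectors. Then $r^2b_\sigma(z,r)=\sum_{i>n}\lambda_i\leq d\lambda_{n+1}$. Also, for all $v,x\in\R^d$,
$$\lambda_{n+1}|\Pi_Vv|^2\leq\int(v\cdot(x-y))^2\,\mathsf g_r(z-y)\,d\sigma(y).$$
Apply Lemma \ref{lemfibre} at a point $x_z\in\supp\sigma$ nearest to $z$, and multiply by $\lambda_{n+1}$. We get
$$b_\sigma(z,r)\lesssim\frac1{r^{n+3}}\int\!\!\int_{B(x_z,12r)}\Bigl(\Omega(w,y)+|z-y|^2\,\frac{\chi_{\{\delta<\ve\}}}{\ve^\alpha}\Bigr)dw\;\mathsf g_r(z-y)\,d\sigma(y).$$
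Here $w$ stays in a bounded set, and $|w-y|\leq12r+2|z-y|$. So, with constants depending on $\sigma$,
$$\int b_\sigma(z,r)\,dz\lesssim\iint e^{-c|w-y|^2/r^2}\Bigl(\frac{\Omega(w,y)}{r^{n+3}}+\frac{\chi_{\{\delta<\ve\}}}{\ve^\alpha r^{n+1}}\Bigr)\vphi(w)\,dw\,d\mu(y).$$
Integration in $r$ gives
$$\int_\ve^1\!\!\int b_\sigma(z,r)\,dz\,\frac{dr}r\lesssim\iint\frac{\Omega(w,y)}{|w-y|^{n+3}}\,\vphi(w)\,dw\,d\mu(y)+\MM(\ve),$$
and Lemma \ref{lemformula} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teorefl}]
(a) Let $\sigma=\mu|_{B(0,R+1)}$. For $|x|\leq R$ and $r\leq1$,
$$\frac{\beta(x,r)^2}{\theta(x,r)}\lesssim\frac1{\mu(B(x,r))}\int_{B(x,r/2)}b_\sigma(z,r)\,dz.$$
Since $\int_{B(z,r/2)}\mu(B(x,r))^{-1}d\mu(x)\leq1$, the claim follows from Fubini's theorem and Lemma \ref{lemb}.

(b) We may assume that $A$ is bounded and that $\sigma=\mu|_A$ has mass one. The function $u_t=\sigma*\mathsf g_{\sqrt t}$ solves $\partial_tu=\frac12\Delta u$. Its entropy $S(t)=\int u_t\log u_t$ and its Fisher information $I(t)=-\int u_t\,\Delta\log u_t$ satisfy the classical identities (see \cite{Vil})
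$$S'=-\tfrac12I,\qquad I'=-\int u_t\,|\nabla^2\log u_t|^2.$$
Furthermore $-t\nabla^2\log u_t(z)=\mathrm{Id}-C(z)$, where $tC(z)$ is the covariance matrix of the probability measure $\mathsf g_{\sqrt t}(z-\cdot)\sigma/u_t(z)$. In particular $tI(t)\leq d$. Let $c_1\geq\dots\geq c_d\geq0$ be the eigenvalues of $C(z)$. Consider the following variant of Perelman's entropy (compare \cite{Ni}):
$$N(t)=S(t)+\frac{d-n}2\log t+\frac t2\,I(t).$$
It satisfies
$$tN'(t)=\frac12\int u_t\Bigl(d-n-\sum_i(1-c_i)^2\Bigr)dz\leq\int u_t\sum_{i>n}c_i\,dz=\int b_\sigma(z,\sqrt t)\,dz.$$
By Lemma \ref{lemb}, $N$ is bounded below on $(0,1]$. Hence so is $S(t)+\frac{d-n}2\log t$. By Jensen's inequality $S(t)\leq\log\int u_t^2$, and therefore $t^{(d-n)/2}\int u_t^2$ is bounded away from zero. This quantity is at most $C\int_AP(x,\sqrt t)\,d\mu(x)$.
\end{proof}

\section{The Riesz transform controls the square function}\label{secmain}

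\subsection{Preliminaries for the proof of Theorem \ref{main1}}

We return to the measure $\mu$ and the notation of Subsection \ref{subdoub}. We may assume that $\mu$ is not supported on an $n$-plane, since otherwise $\WW(\mu)=0$. Define
$$\Theta(x,r)=\int\frac{r^{1/2}\,d\mu(y)}{(r+|x-y|)^{n+1/2}},\qquad H(x,r)=\min_L\int\frac{r\,\dist(y,L)^2}{(r+|x-y|)^{n+3}}\,d\mu(y),$$
and the excess $e=(H/\Theta)^{1/2}$. Then $0<H\leq P\leq\Theta$, so $0<e\leq1$. Also $\beta^2\lesssim H$ and $\theta\lesssim\Theta\lesssim\theta_0$, and $\Theta\approx\theta$ on $\DD$. Each of the functions $f=\Theta,H,e$ satisfies
\begin{equation}\label{eqslow}
\Bigl|\log\frac{f(y,s)}{f(x,r)}\Bigr|\leq C\Bigl(\Bigl|\log\frac sr\Bigr|+\log\Bigl(1+\frac{|x-y|}r\Bigr)\Bigr).
\end{equation}
In particular $\dot e:=r\,\partial_r\log e^2$ exists for a.e.\ $r$ and is bounded. Given parameters $\eta,\ve\in(0,1]$, to be fixed later, we put
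$$a=\Bigl(1+\frac{e^2}{\ve^2}\Bigr)^{-\eta},\qquad \kappa=\frac{e^2}{\ve^2+e^2}.$$
Then $-r\,\partial_ra=\eta\,\kappa\,\dot e\,a$, and $a$ satisfies \eqref{eqslow} with $C\eta$ in place of $C$. Constants do not depend on $\eta$ or $\ve$ unless this is indicated.

For $x\in\R^d$ and $r>0$, let $Q$ be the dyadic cube containing $x$ with side $\ell(Q)\in(r/2,r]$, and let $z_Q$ be its center. We denote by $L_{x,r}$ a plane $L_Q$, fixed once for each $Q$, which attains $H(z_Q,\ell(Q))$. We let $\Pi_{x,r}$ be the orthogonal projection onto the subspace parallel to it, and
$$\fd(x,r)=\min\bigl(1,\dist(x,L_{x,r})/r\bigr).$$
Finally, let $\sigma_r=a(\cdot,r)\mu$ and
$$u_r(w)=\frac1{r^n}\int \exp\Bigl(-\frac{|w-y|^2}{2r^2}\Bigr)d\sigma_r(y),$$
$$v_r(w)=\frac1{r^{n+1}}\int\Pi_{y,r}(y-w)\,\exp\Bigl(-\frac{|w-y|^2}{2r^2}\Bigr)d\sigma_r(y),$$
$$\fg(x,r)=\frac1{a(x,r)^3\,\Theta(x,r)^3\,r^d}\int_{B(x,r)}u_r\,|v_r|^2\,dw.$$
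The coefficient $\fg$ is bounded. It measures the variation of the density along the approximating planes. The quantities $e$, $\dot e$, $a$, $\fd$, $\fg$ are unchanged when $\mu$ is rescaled or multiplied by a constant, provided the planes are rescaled with it.

\subsection{A cubic energy}

For three points $x,y,z$, let $\bar x,\bar y,\bar z$ be their positions relative to their centroid, and let $\Sigma=|\bar x|^2+|\bar y|^2+|\bar z|^2$. We set
$$\Phi(r)=\frac1{r^{2n}}\iiint\exp\Bigl(-\frac\Sigma{2r^2}\Bigr)\,d\sigma_r(x)\,d\sigma_r(y)\,d\sigma_r(z).$$
This function is locally Lipschitz, and $0\leq\Phi\lesssim\theta_0^2\mu(\R^d)$.

\begin{lemma}\label{lemcubic}
There is a function $W$, with $0\leq W\lesssim1$ everywhere and $W\gtrsim1$ on $\DD$, such that for a.e.\ $r$
$$-r\,\Phi'(r)\geq\int\bigl(c\,\fg-Ce^2+\eta\,W\kappa\,\dot e\bigr)\,a^3\,\Theta^2\,d\mu.$$
\end{lemma}

\begin{proof}
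We may take $r=1$, and we drop $r$ from the notation. Write $[f]$ for the integral of $f\exp(-\Sigma/2)$ with respect to $\sigma\times\sigma\times\sigma$. Differentiating the three factors $a$ produces the last term in the lemma, with
$$W(x)=\frac3{a(x)^2\Theta(x)^2}\iint\exp(-\Sigma/2)\,d\sigma(y)\,d\sigma(z).$$
The bounds for $W$ follow from \eqref{eqslow}. Since $\bar x\cdot\bar y+\bar y\cdot\bar z+\bar z\cdot\bar x=-\Sigma/2$, the rest of $-\Phi'$ equals
$$[2n-\Sigma]=6\,[\bar x\cdot\bar y+n/3].$$
On the other hand, computing the Gaussian integral in $w$,
$$\Bigl(\frac3{2\pi}\Bigr)^{d/2}\int u\,|v|^2\,dw=\bigl[\Pi_x\bar x\cdot\Pi_y\bar y+\tfrac13\tr(\Pi_x\Pi_y)\bigr].$$
We have $\tr(\Pi_x\Pi_y)\leq n$. With $N_x=\mathrm{Id}-\Pi_x$, we also have
$$\Pi_x\bar x\cdot\Pi_y\bar y-\bar x\cdot\bar y=N_x\bar x\cdot N_y\bar y-N_x\bar x\cdot N_x\bar y-N_y\bar x\cdot N_y\bar y.$$
This is at most $C\Delta$, where $\Delta$ is the sum of the squared distances of $x,y,z$ to $L_x$ and $L_y$. Hence
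$$[2n-\Sigma]\geq c\int u\,|v|^2\,dw-C\,[\Delta].$$
Since $\int_{B(w,1)}\Theta^{-1}d\mu\lesssim1$, Fubini's theorem gives $\int\fg\,a^3\Theta^2\,d\mu\lesssim\int u|v|^2\,dw$.

To estimate $[\Delta]$, consider three cubes $Q_1,Q_2,Q_3$ of the generation used to define the planes, and let $s$ be the diameter of their union. For any indices $i,j,l$, \eqref{eqslow} gives
$$\int_{Q_j}\dist(\cdot,L_{Q_i})^2\,d\mu\lesssim s^C\inf_{Q_l}H,\qquad \mu(Q_j)\lesssim s^C\inf_{Q_l}\Theta,\qquad \sup_{Q_j}a\lesssim s^C\inf_{Q_l}a.$$
So $Q_1\times Q_2\times Q_3$ contributes at most $Cs^C\exp(-cs^2)\sum_l\int_{Q_l}a^3\Theta H\,d\mu$. Summing, we get $[\Delta]\lesssim\int e^2a^3\Theta^2\,d\mu$.
\end{proof}

\subsection{Pairs with small excess}

Let $\ZZ$ be the set of pairs $(x,r)\in\DD$ such that $\theta(x,r/2)<2^{-1/4}\theta(x,r)$.

\begin{lemma}\label{lemflat}
There is $N_0=N_0(n,d)$ with the following property. Suppose that $\eta\leq1/N_0$, that $(x,r)\in\DD$, and that $e$, $\fg$ and $\omega_{N_0}$ are at most $1/N_0$ at $(x,r)$.
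\begin{enumerate}
\item[(a)] If $\fd(x,r)\leq1/N_0$, then $(x,r)\notin\ZZ$.
\item[(b)] If $\omega_{N_0}(x,r)\leq e(x,r)/N_0$ and $\dot e(x,r)$ exists, then $\dot e(x,r)\geq1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that for each $j$ there is a counterexample with $N_0=j$. Rescale it to a measure $\mu_j$ which satisfies \eqref{eqgrowth}, with $(x,r)=(0,1)$. We pass to subsequences freely. By Lemma \ref{lemcompact}, $\mu_j$ tends to an admissible measure $\nu$ with $\nu(B(0,1))\geq1$.

Let $L_j$ be a plane which attains $H_j:=H_{\mu_j}(0,1)$. Since $H_j\to0$, the planes $L_j$ tend to a plane $L\supset\supp\nu$. As $\nu$ vanishes on $(n-1)$-planes, no other $n$-plane contains $\supp\nu$. By \eqref{eqslow}, it follows that the planes $L_{y,1}$ associated with $\mu_j$ also tend to $L$, locally uniformly in $y$. Since $\eta\to0$, we have $a(y,1)/a(0,1)\to1$ locally uniformly, with a uniform polynomial bound.

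Let $u(w)=\int\exp(-|w-y|^2/2)\,d\nu(y)$. The condition $\fg\to0$ now shows that the derivatives of $u$ along $L$ vanish on $B(0,1)$. By analyticity they vanish everywhere. Convolution with a Gaussian is injective on tempered measures, so $\nu$ is invariant under translations along $L$. That is, $\nu$ is a positive multiple of $\HH^n|_L$.

If (a) fails for all $j$, then $0\in L$, and $\theta_{\mu_j}(0,1/2)/\theta_{\mu_j}(0,1)\to1$. This is a contradiction.

Assume then that (b) fails for all $j$. Let $f_j(y)$ be the vector from the point of $L_j$ nearest to $y$ to the point $y$, divided by $H_j^{1/2}$. Put $d\lambda_j=(1+|y|)^{-n-3}d\mu_j$, so that $\int|f_j|^2d\lambda_j=1$. We can compute $\partial_rH$ keeping the minimizing plane fixed, and $r\partial_r\log\Theta\leq1/2$. Thus
$$\dot e(0,1)\geq\frac12-(n+3)\int\frac{|f_j|^2}{1+|y|}\,d\lambda_j.$$
We will reach a contradiction by showing that
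\begin{equation}\label{eqstrong}
\int_{B(0,R)}|f_j|^2\,d\mu_j\to0\quad\text{for every }R.
\end{equation}

Norms and energies with index $j$ refer to $\mu_j$. Let $N_j$ be the orthogonal projection onto $L_j^\perp$. For a test function $\psi$ we have $\langle\RR\mu_j,N_j\psi\rangle=H_j^{1/2}\EE_j(f_j,\psi)$. Also $\osc_{\mu_j}(B(0,j))\lesssim H_j^{1/2}/j$. So
\begin{equation}\label{eqalmost}
|\EE_j(f_j,\psi)|\lesssim j^{-1}\bigl(\|\psi\|_j+\EE_j(\psi)^{1/2}\bigr)
\end{equation}
for all test functions for $B(0,j)$. Moreover $|f_j|\lesssim H_j^{-1/2}$ on bounded sets. Hence the terms with $\omega$ in \eqref{eqhardy} and \eqref{eqcut} stay bounded in the applications below. Finally, by \eqref{eqgrowth} and Cauchy--Schwarz,
\begin{equation}\label{eqtail}
\int_{|y|>R'}\Bigl(\frac1{|y|^{n+1}}+\frac{|f_j(y)|}{|y|^{n+2}}\Bigr)\,d\mu_j(y)\lesssim(R')^{-3/8}\quad\text{for }R'\geq1.
\end{equation}

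\emph{Step 1. Energy bound.}
Fix $R\geq2$ and $\zeta=\zeta_R$. Constants may now depend on $R$, and $j$ is large. Let $\tilde f_j=f_j-c_j$, where the bounded vectors $c_j$ are chosen so that $\zeta^2\tilde f_j$ is a test function. Then
\begin{equation}\label{eqcacc}
\EE_j(\zeta\tilde f_j)=\EE_j(f_j,\zeta^2\tilde f_j)+\frac12\iint\frac{(\zeta(x)-\zeta(y))^2\,\tilde f_j(x)\cdot\tilde f_j(y)}{|x-y|^{n+1}}\,d\mu_j(x)\,d\mu_j(y).
\end{equation}
Write $E_j=1+\EE_j(\zeta\tilde f_j)$. By \eqref{eqhardy}, $\int|\zeta\tilde f_j|^2U_1\,d\mu_j\lesssim E_j$, and therefore $\EE_j(\zeta^2\tilde f_j)\lesssim E_j$. So the first term on the right of \eqref{eqcacc} is $O(E_j/j)$, by \eqref{eqalmost}.

In the double integral, the region $|x-y|\leq\tau$ contributes $O(\tau^{\gamma/2}E_j)$, by \eqref{eqcut}. For $R'\geq2R$, the region where $|x|$ or $|y|$ exceeds $R'$ contributes $O((R')^{-3/8})$, by \eqref{eqtail} and because $\zeta^2\tilde f_j$ has mean zero. On the remaining region
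$$\Delta_{\tau,R'}=\{|x|,|y|\leq R',\ |x-y|>\tau\}$$
the kernel is bounded. Fixing a small $\tau$, we conclude that $E_j\lesssim1$. Since $R$ is arbitrary, this and \eqref{eqhardy} give
\begin{equation}\label{eqlocal}
\limsup_j\iint_{B\times B}\frac{|f_j(x)-f_j(y)|^2}{|x-y|^{n+1}}\,d\mu_j(x)\,d\mu_j(y)<\infty\quad\text{for every ball }B.
\end{equation}

\emph{Step 2. The weak limit is zero.}
We may assume that $f_j\mu_j\to f\nu$ weakly, where
\begin{equation}\label{eqfweight}
\int|f|^2\,(1+|y|)^{-n-3}\,d\nu\leq1.
\end{equation}
Let $\psi\in C_c^\infty(\R^d;\R^d)$ have $\int\psi\,d\nu=0$, and correct it to test functions $\psi_j$ as in Lemma \ref{lemcompact}. By \eqref{eqalmost}, $\EE_j(f_j,\psi_j)\to0$. The complement of $\Delta_{\tau,R'}$ contributes $O(\tau^{\gamma/2}+(R')^{-3/8})$ to this energy, by \eqref{eqlocal}, \eqref{eqdiffuse} and \eqref{eqtail}. On $\Delta_{\tau,R'}$ we can pass to the limit, since its boundary is $\nu\times\nu$-null and the $f_j$ are locally bounded in $L^2(\mu_j)$. Letting $\tau\to0$ and $R'\to\infty$, we get
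$$\int_Lf\cdot(-\Delta_L)^{1/2}\psi\;d\HH^n=0.$$
For Schwartz functions $\psi$ on $L$ with mean zero, $(1+|y|)^{n+2}|(-\Delta_L)^{1/2}\psi|$ is bounded by a Schwartz seminorm of $\psi$. By \eqref{eqfweight}, the identity extends to all of them. So the Fourier transform of $f$ is supported at the origin, and $f$ is a polynomial. By \eqref{eqfweight} again, it is affine.

The minimizing plane $L_j$ passes through the center of mass of $\lambda_j$ and is parallel to a span of eigenvectors of its covariance matrix. Hence the components of $f_j$ are orthogonal in $L^2(\lambda_j)$ to the affine functions of the projection onto $L_j$. By \eqref{eqtail} this passes to the limit. Thus $f=0$.

\emph{Step 3. Strong convergence.}
Now $c_j\to0$ and $\tilde f_j\mu_j\to0$ weakly. So the contribution of $\Delta_{\tau,R'}$ to \eqref{eqcacc} tends to $0$, and the estimates of Step 1 show that $\EE_j(\zeta\tilde f_j)\to0$. For large $R$, the mass $\mu_j(B(0,2R)\setminus B(0,R))$ is bounded below, and so $\|\zeta\tilde f_j\|_j^2\lesssim\EE_j(\zeta\tilde f_j)$. This proves \eqref{eqstrong}.
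\end{proof}

\subsection{Pairs with large excess}

For $t<r$, put
$$J(y;t,r)=\int_t^r\frac{\beta(y,s)^2}{\Theta(y,s)}\,\frac{ds}s.$$
The next lemma is the only place where Section \ref{secrefl} is used.

\begin{lemma}\label{lemrough}
For every $\Lambda>0$ there is $N=N(\Lambda,n,d)$ such that, if $(x,r)\in\DD$ and $\omega_N(x,r)\leq1/N$, then
$$\int_{B(x,2r)}\int_{r/N}^r\Theta(y,t)^2\exp(-J(y;t,r))\,\frac{dt}t\,d\mu(y)\geq\Lambda\,\theta(x,r)^2\mu(B(x,r)).$$
\end{lemma}

\begin{proof}
Otherwise, after rescaling, there are measures $\mu_j$ as in Lemma \ref{lemcompact} with $\int_{B(0,2)}F_j\,d\mu_j<\Lambda$, where
$$F_j(y)=\int_{1/j}^1\Theta_{\mu_j}(y,t)^2\exp(-J_{\mu_j}(y;t,1))\,\frac{dt}t.$$
Let $\nu$ be the reflectionless limit. If $y_j\to y$, then $\Theta_{\mu_j}(y_j,t)\to\Theta_\nu(y,t)$ by \eqref{eqgrowth}, and $\limsup_j\beta_{\mu_j}(y_j,t)\leq\beta_\nu(y,t)$. Since $\beta^2/\Theta$ is uniformly bounded, Fatou's lemma gives
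$$\liminf_jF_j(y_j)\geq F_\infty(y):=\int_0^1\Theta_\nu(y,t)^2\exp(-J_\nu(y;0,1))\,\frac{dt}t.$$
By weak convergence, it follows that $\int_{B(0,1)}F_\infty\,d\nu\leq\Lambda$.

By Theorem \ref{teorefl}(a), $J_\nu(\cdot\,;0,1)$ is bounded on some set $A\subset B(0,1)$ with $\nu(A)>0$. By Theorem \ref{teorefl}(b) and Cauchy--Schwarz, $\int_A\Theta_\nu(y,t)^2\,d\nu$ is bounded away from zero for $t\leq1$. So $\int_AF_\infty\,d\nu=\infty$, which is a contradiction.
\end{proof}

The exponential factor will prevent us from counting the same small ball too many times, because of the following observation.

\begin{lemma}\label{lemJ}
For every $\ve_1>0$ there is $R=R(\ve_1,n,d)>1$ such that $J(y;r,Rr)\geq1/R$ whenever $(x,r)\in\DD$, $e(x,r)\geq\ve_1$ and $y\in B(x,2r)$.
\end{lemma}

\begin{proof}
Rescale so that $(x,r)=(0,1)$ and \eqref{eqgrowth} holds. Let $s\geq4$, and let $L$ be a plane which attains $\beta(y,s)$. If $\dist(0,L)>2$, then $s^{n+2}\beta(y,s)^2\geq1$. Otherwise, using $L$ in the definition of $H$,
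$$\ve_1^2\lesssim H(0,1)\lesssim s^{n+2}\beta(y,s)^2+s^{-3/4}.$$
In both cases $\beta(y,s)^2\gtrsim\ve_1^2s^{-n-2}$ for $s\geq s_0(\ve_1)$. Since $\Theta(y,s)\lesssim s^{1/4}$, it suffices to integrate over $[s_0,2s_0]$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

The parameters will be chosen in the order $\eta,\ve_1,\Lambda,N,\ve$, and will depend only on $n$ and $d$. Fix $r_0>0$ and consider the finite measure
$$d\fm=a^3\,\Theta^2\,d\mu(x)\,\frac{dr}r\qquad\text{on }\supp\mu\times(r_0,\infty).$$
Put $\mathcal O=\|F\|^2+\theta_0^2\mu(\R^d)$ and
$$X=\int\kappa\,d\fm,\qquad Y=\int_\DD(e^2+\fd^2)\,d\fm,\qquad \mathcal G=\int\fg\,d\fm.$$
These quantities are finite. We have $\beta^2\theta\lesssim e^2\Theta^2\leq C_\ve\,\kappa\,a^3\Theta^2$. So the theorem follows if we prove that $X\lesssim\mathcal O$ uniformly in $r_0$.

\emph{Step 1. Estimate of $X$ by $Y$.}
Integrating Lemma \ref{lemcubic} over $r>r_0$, we get
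\begin{equation}\label{eqmaster}
c\,\mathcal G+\eta\int W\kappa\,\dot e\,d\fm\leq C\mathcal O+C\int e^2\,d\fm.
\end{equation}
Let $\eta\leq1/N_0$, and let $\mathcal A$ be the set of pairs in $\DD$ at which $e$, $\fg$ and $\omega_{N_0}$ are at most $1/N_0$. By Chebyshev's inequality and Lemmas \ref{lembessel} and \ref{lemflat}(a),
\begin{equation}\label{eqbad}
\fm(\DD\setminus\mathcal A)+\fm(\ZZ)\lesssim Y+\mathcal G+\mathcal O.
\end{equation}

If $(x,r)\notin\DD$, let $k$ be the first index at which $2^{-j/4}\theta(x,2^jr)$, $j\geq0$, attains its maximum. Then $k\geq1$, $(x,2^kr)\in\ZZ$, and
$$\Theta(x,r)\lesssim\sum_{j\geq0}2^{-j/2}\theta(x,2^jr)\lesssim2^{-k/4}\theta(x,2^kr).$$
By \eqref{eqslow}, if $\eta$ is small enough we have
$$(a^3\Theta^2)(x,r)\lesssim2^{-k/4}(a^3\Theta^2)(x,2^kr),\qquad e(x,r)^2\leq\min\bigl(1,2^{Ck}e(x,2^kr)^2\bigr).$$
Summing over $k$, we obtain $\fm(\DD^c)\lesssim\fm(\ZZ)$ and
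\begin{equation}\label{eqnd}
\int_{\DD^c}e^2\,d\fm\lesssim\sum_{k\geq1}2^{-k/4}\min\bigl(\fm(\ZZ),2^{Ck}Y\bigr)\lesssim\eta\,\fm(\ZZ)+C_\eta Y.
\end{equation}

By Lemma \ref{lemflat}(b), at almost every pair of $\mathcal A$ either $\dot e\geq1/4$ or $\kappa\leq e^2/\ve^2\lesssim\omega_{N_0}^2/\ve^2$. Since $\kappa$, $W$ and $\dot e$ are bounded, Lemma \ref{lembessel} and \eqref{eqbad} give
$$\int W\kappa\,\dot e\,d\fm\geq cX-C\fm(\mathcal A^c)-C\ve^{-2}\mathcal O\geq cX-C\bigl(Y+\mathcal G+\ve^{-2}\mathcal O\bigr).$$
Together with \eqref{eqmaster}, \eqref{eqbad} and \eqref{eqnd}, this yields
$$c\,\mathcal G+c\,\eta X\leq C\eta\,\mathcal G+C_\eta\bigl(Y+\ve^{-2}\mathcal O\bigr).$$
We now fix $\eta$ so small that $\mathcal G$ is absorbed. With a constant independent of $\ve$, we have
\begin{equation}\label{eqXY}
X\lesssim Y+\ve^{-2}\mathcal O.
\end{equation}

\emph{Step 2. Estimate of $Y$.}
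Let $\ve\leq\ve_1\leq1$ and $\mathcal B=\DD\cap\{e\geq\ve_1\}$. Suppose that $(x,r)\in\DD\setminus\mathcal B$, and let $Q$ be the cube which defines $L_{x,r}$. Then
$$\int_Q\fd(y,r)^2\,d\mu(y)\lesssim r^nH(x,r)\approx\int_{B(x,r)}e(y,r)^2\,d\mu(y).$$
On $Q\cup B(x,r)$ the weight $a^3\Theta^2$ varies by a bounded factor, and $e(\cdot,r)\leq C\ve_1$. For fixed $r$, choose one such point $x$ in each cube that contains any. The resulting balls have bounded overlap. Since $e^2=\kappa(\ve^2+e^2)$, we deduce that
$$Y\lesssim\int_{\{e\leq C\ve_1\}}e^2\,d\fm+\fm(\mathcal B)\lesssim\ve_1^2X+\fm(\mathcal B).$$
We fix $\ve_1$ so small that \eqref{eqXY} becomes
\begin{equation}\label{eqXB}
X\leq C_1\bigl(\fm(\mathcal B)+\ve^{-2}\mathcal O\bigr)\qquad\text{for all }\ve\leq\ve_1.
\end{equation}

\emph{Step 3. Estimate of $\fm(\mathcal B)$.}
Given $\Lambda$, take $N$ from Lemma \ref{lemrough}. Let $\mathcal B'$ be the set of pairs in $\mathcal B$ with $\omega_N\leq1/N$ and $r>Nr_0$. By Lemma \ref{lembessel} and the bound $\Theta\lesssim\theta_0$, we have $\fm(\mathcal B\setminus\mathcal B')\leq C_N\mathcal O$.

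Let $(x,r)\in\mathcal B'$, $y\in B(x,2r)$ and $r/N\leq t\leq r$. Since $e(x,r)\geq\ve_1$ and $e(y,t)\leq1$, we have $a(x,r)\leq(2/\ve_1^2)^\eta a(y,t)$. By \eqref{eqslow}, if $\ve$ is small enough in terms of $N$ and $\ve_1$, then $e(y,t)\geq\ve$, that is, $\kappa(y,t)\geq1/2$. Also $\mu(B(y,2r))\lesssim\mu(B(x,r))$. So Lemma \ref{lemrough} gives
$$\Lambda\,(a^3\Theta^2)(x,r)\lesssim\int_{B(x,2r)\times(r_0,r]}\frac{\kappa(y,t)\,\exp(-J(y;t,r))}{\mu(B(y,2r))}\,d\fm(y,t),$$
with a constant independent of $\Lambda$, $N$ and $\ve$. We integrate this over $\mathcal B'$ against $d\mu(x)\frac{dr}r$. With $R$ as in Lemma \ref{lemJ}, Fubini's theorem yields
$$\Lambda\,\fm(\mathcal B')\lesssim\int\kappa(y,t)\int_t^\infty\chi_{\{J(y;r,Rr)\geq1/R\}}\exp(-J(y;t,r))\,\frac{dr}r\;d\fm(y,t).$$
The inner integral is at most
$$2R\int_t^\infty\bigl(\exp(-J(y;t,r))-\exp(-J(y;t,Rr))\bigr)\,\frac{dr}r\leq2R\log R.$$
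Thus $\fm(\mathcal B)\leq C_2\Lambda^{-1}X+C_N\mathcal O$, with $C_2$ independent of $\Lambda$, $N$ and $\ve$. Choose $\Lambda=2C_1C_2$, which determines $N$ and then $\ve$. From \eqref{eqXB} we get $X\lesssim\mathcal O$, and Theorem \ref{main1} is proved. \qed

\section{Proofs of Theorems \ref{main2} and \ref{main3}}\label{seclast}

We use four known results, valid for all $0<n<d$.

\begin{enumerate}
\item[(i)] If $\mu$ has no atoms and the Riesz transform is bounded in $L^2(\mu)$, then $\mu$ has $n$-growth \cite[Part III, Proposition 1.4]{Da}.

\item[(ii)] Let $T$ be a singular integral as in Theorem \ref{main2}(c), and let $\sigma$ be compactly supported with $n$-growth. Then $\sup_\ve\|T_\ve\sigma\|_{L^2(\sigma)}^2\lesssim\sigma(\R^d)+\WW(\sigma)$, with a constant depending on the kernel and on the growth constant \cite[Main Lemma]{Gi}.

\item[(iii)] A finite measure $\sigma$ is $n$-rectifiable if, for $\sigma$-a.e.\ $x$,
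$$0<\limsup_{r\to0}\theta_\sigma(x,r)<\infty\quad\text{and}\quad\int_0^1\beta_\sigma(x,r)^2\,\theta_\sigma(x,r)\,\frac{dr}r<\infty.$$
This is \cite[Theorem 1.1]{AT} in the stronger form, also given in that paper, in which the integrand is multiplied by a power of the density.

\item[(iv)] Let $\mu$ be finite and compactly supported. Suppose that $\sup_r\theta_\mu(x,r)$ and $\sup_\ve|\RR_\ve\mu(x)|$ are finite on a set $A$ with $\mu(A)>0$. Then there is $A'\subset A$ with $\mu(A')>0$ such that the Riesz transform is bounded in $L^2(\mu|_{A'})$. This is a consequence of the $Tb$ theorem of Nazarov, Treil and Volberg; see \cite{NTrV}, \cite{Vo}, and \cite[Chapter 8]{Tobook} for an exposition in the case of the Cauchy kernel.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main2}]
Assume (a). By (i), $\mu$ has $n$-growth. For each ball $B$ we have $\|\RR_\ve(\mu|_B)\|_{L^2(\mu|_B)}^2\lesssim\mu(B)$, and Theorem \ref{main1} applied to $\mu|_B$ gives (b).

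Assume (b). By (ii), $\|T_\ve(\mu|_B)\|_{L^2(\mu|_B)}^2\lesssim\mu(B)$ for all $B$ and $\ve$. As in \cite{Gi}, the non-homogeneous $T1$ theorem then gives (c). Finally, (c) contains (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The upper density of $\mu=\HH^n|_E$ is positive and finite $\mu$-a.e. If the Riesz transform is bounded in $L^2(\mu)$, then $\WW(\mu)<\infty$ by (i) and Theorem \ref{main1}, and $E$ is $n$-rectifiable by (iii).

Suppose now that $\sup_\ve|\RR_\ve\mu|<\infty$ $\mu$-a.e. This property is preserved when we intersect $E$ with an open ball, so we may assume that $E$ is bounded. If the purely unrectifiable part of $E$ had positive measure, (iv) would give a subset of it of positive measure with bounded Riesz transform. This contradicts the case already proved.
\end{proof}

\end{document}
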